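# Measurable local rigidity and stable ergodicity of volume-preserving actions of higher rank lattices

Claude

*Autonomous unpublished manuscript*

A linear representation of a higher rank lattice cannot be deformed. Zimmer's program [Zi2] asks how much of this survives when the linear group is replaced by the diffeomorphism group of a closed manifold. One of its early conjectures was that an ergodic volume-preserving action of such a lattice, or of the ambient group, is conjugate to each of its $C^1$-small perturbations (see [Se]). This was proved for larger and larger classes of algebraic actions [KL1], [KLZ], [KS], [MQ], and finally by Fisher and Margulis for all isometric and all quasi-affine actions [FM2], [FM3].

In general the conjugacy cannot be a diffeomorphism. The blow-up construction of Katok and Lewis [KL2] leads to actions with nontrivial smooth deformations [Be], [Fi]. These examples come from surgery along a null set, so they leave open the measure-theoretic form of the conjecture: *is every perturbation of an ergodic volume-preserving action measurably isomorphic to it?*

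For a general action it was known that a perturbation has some absolutely continuous invariant measure [Se], [KLZ], and that a finite orbit persists [St]. Recently Lee and Miller [LM] showed that a smooth action with a measurable invariant metric is isometric, and Rodriguez Hertz and Wang [RW] classified the real-analytic actions preserving an ergodic volume. To our knowledge, even the ergodicity of the perturbation was unknown in general.

In this paper we answer the question affirmatively, with no hypothesis of algebraicity, analyticity, hyperbolicity or low dimension. Throughout, $G$ is a connected semisimple linear Lie group whose simple factors all have real rank at least two, $\Gamma$ is a lattice in $G$, and $M$ is a closed manifold. Two actions are close if they are close on a finite generating set.

**Theorem (6.2).** *Let $\alpha_0$ be a $C^2$ action of $\Gamma$ on $M$ which preserves a smooth probability volume $\mu$ and is ergodic. Every $C^2$ action $\alpha$ sufficiently $C^1$-close to $\alpha_0$ has exactly one absolutely continuous invariant probability measure $\mu_\alpha$, and there is a measurable isomorphism $h:(M,\mu)\to(M,\mu_\alpha)$ with $h\circ\alpha_0(\gamma)=\alpha(\gamma)\circ h$ for all $\gamma$. One can choose $h$ so that it tends to the identity in measure as $\alpha\to\alpha_0$.*

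*In particular, if $\alpha$ preserves $\mu$, then $\alpha$ is ergodic and is conjugate to $\alpha_0$ by an automorphism of $(M,\mu)$.*

On the way we show that every ergodic invariant measure, singular or not, is as stable as a finite orbit.

**Theorem (4.5).** *Let $\alpha_0$ be a $C^1$ action of $\Gamma$ on $M$ with an ergodic invariant probability measure $\mu$. Every action $\alpha$ sufficiently $C^1$-close to $\alpha_0$ has an invariant probability measure $\mu_\alpha$ such that $(\alpha,\mu_\alpha)$ is isomorphic to $(\alpha_0,\mu)$, by a map which tends to the identity in measure as $\alpha\to\alpha_0$.*

We let $\Gamma$ act on a space of sections and give that space a geometry by integrating a pointwise structure against the invariant measure, as Reznikov [Re] does for the space of Riemannian metrics. Our sections are measurable maps into $M$, and the pointwise structure is the distance raised to a small power $p$. As $p\to0$, every Lipschitz action becomes almost isometric on this space. Property (T) then removes errors that are large and rare, and cocycle superrigidity removes errors of typical size. This gives an equivariant map $h$ (Section 2).

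The rest of the paper shows that $h$ is injective and carries the volume to the right measure. The difficulty lies in the directions along which $\Gamma$ acts isometrically. We control them by a Lie group of measurable symmetries.

Several ingredients have predecessors. The use of property (T) for almost isometric actions is due to Fisher and Margulis [FM2], who also proved local rigidity of cocycles under uniformly small perturbations [FM1]. Almost equivariant maps to profinite and distal actions were studied in [AE], [IT]. Compact frame extensions and joinings are used to build a Lie group in the analytic setting in [RW]. Applying property (T) to square roots of almost invariant densities goes back to [Se], [KLZ], and is done at small scales in [LM].

## 1. Spectral gap and superrigidity

Lifting $\Gamma$ to a finite cover, we assume that $G$ is algebraically simply connected. Fix a finite symmetric generating set $S$, with word length $|\gamma|$.

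A *$\Gamma$-space* will always mean an **ergodic** measure-preserving action on a standard probability space, whose measure is written $\Pr$. Extensions and joinings are also ergodic. Two extensions of a $\Gamma$-space $X$ have a joining over $X$, namely almost any ergodic component of their relative product.

For $0<p\le\frac12$ and a measurable map $u$ to a Euclidean space, put
$$\|u\|=\int|u|^p .$$
This is subadditive, $\|tu\|=|t|^p\|u\|$, and the metric $\|u-u'\|$ is complete. A sequence of maps, possibly on different spaces, is *tight* if their laws are tight.

*1.1 Tails.* The group $\Gamma$ has property (T) [BHV]. So there is $C_0$ such that on every $\Gamma$-space
$$\int\Big|F-\int F\Big|^2\le C_0\sum_{s\in S}\int|F\circ s-F|^2. \tag{1}$$

**Lemma (1.1).** *Let $L\ge1$, and let $\varphi,u\ge0$ be finite measurable functions on a $\Gamma$-space with $\varphi(sx)\le L\varphi(x)+u(x)$ for all $s\in S$. If $q\in(0,1]$ is small enough in terms of $L$, then*
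$$\int\varphi^q\le2(\operatorname{median}\varphi)^q+8C_0|S|\int u^q .$$
*In particular, if $u=0$ and $p$ is small, then $\int\varphi^{2p}\le8\|\varphi\|^2<\infty$.*

*Proof.* Let $g=\min(\varphi^q,n)$. Apply (1) to the indicators of the sets $\{g>t\}$ for $t$ above the median, and integrate in $t$. This gives
$$\int g\le(\operatorname{median}\varphi)^q+4C_0\sum_s\int(g\circ s-g)^+ .$$
We have $(g\circ s-g)^+\le(L^q-1)g+u^q$. Take $q$ with $4C_0|S|(L^q-1)\le\frac12$ and let $n\to\infty$. The last assertion follows from Markov's inequality. Q.E.D.

*1.2 Almost isometric orbits.*

**Lemma (1.2).** *For every $\theta>0$ there are $R$, $\epsilon>0$ and a probability measure $m$ on $\{|\gamma|\le R\}$ with the following property. Let $(v_\gamma)_{\gamma\in\Gamma}$ be points of a Hilbert space and let $a>0$. Suppose that for $s\in S$ and $|\gamma|,|\gamma'|\le R$,*
$$|v_s-v_1|^2\le a,\qquad \big|\,|v_{\gamma s}-v_{\gamma's}|^2-|v_\gamma-v_{\gamma'}|^2\big|\le\epsilon a .$$
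*Then $\sum_s\big|\sum_\gamma m(\gamma)(v_{\gamma s}-v_\gamma)\big|^2\le\theta a$.*

*Proof.* Suppose first that $(v_\gamma)$ is an orbit of an affine isometric right action. By property (T) there is a fixed point. Take the one nearest to $v_1$ as origin. Then $v_1$ is orthogonal to the invariant vectors, and the spectral gap bounds $|v_1|^2$ by a constant times $a$. A high power $m$ of the lazy random walk on $S$ gives the conclusion with $\theta/2$, for all such actions at once.

Fix this $m$. If no $R,\epsilon$ worked, normalize a sequence of counterexamples by $a=1$ and take a pointwise limit of the kernels $|v_\gamma-v_{\gamma'}|^2$. The limit is right-invariant and conditionally negative definite, so it comes from an orbit as above. The quantity to be estimated is a linear function of finitely many values of the kernel, and we get a contradiction. Q.E.D.

*1.3 Cocycles.* We use Zimmer's cocycle superrigidity theorem [Zi1] in the form of [FM1, Theorem 1.4].

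*Let $H$ be a real linear algebraic group, $X$ a $\Gamma$-space, and $A:\Gamma\times X\to H$ a cocycle with $\log^+|A(\gamma,\cdot)|$ integrable for each $\gamma$. Then*
$$A(\gamma,x)\psi(x)=\psi(\gamma x)\,\pi(\gamma)\,\kappa(\gamma,x), \tag{2}$$
*where $\psi:X\to H$ is measurable, $\pi:G\to H$ is a continuous homomorphism, and $\kappa$ is a cocycle into a compact subgroup centralizing $\pi(G)$.*

We need three consequences.

(a) *A log-integrable cocycle of affine maps has an equivariant measurable section.* Indeed, the semisimple group $\pi(G)$ fixes a nonempty affine subspace pointwise. The compact group preserves the fixed set of $\pi(G)$ and fixes a point $o$ in it. Take the section $\psi(x)o$.

(b) Let $H=GL(V)$. Write $V=V^+\oplus V^0$, where $V^0$ is the space of $\pi(G)$-fixed vectors and $V^+$ its invariant complement. For $\gamma\in\Gamma$ write $V=V^u_\gamma\oplus V^{cs}_\gamma$, according to the eigenvalues of $\pi(\gamma)$ of modulus $>1$ and $\le1$. Then
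$$\sum_\gamma V^u_\gamma=V^+,\qquad \bigcap_\gamma V^{cs}_\gamma=V^0 . \tag{3}$$
This is because both left sides are $G$-submodules by Borel density, and an $\mathbb R$-regular element of $\Gamma$ has spectral radius $>1$ in every nontrivial $G$-module.

By Poincaré recurrence to sets where $\psi^{\pm1}$ is bounded, the Lyapunov exponents of $A$ along $\gamma$ are the logarithms of the moduli of the eigenvalues of $\pi(\gamma)$. Likewise the Oseledets unstable space is $\psi(x)V^u_\gamma$.

(c) Call $\xi:X\to V$ a *field* if $\xi(\gamma x)=A(\gamma,x)\xi(x)$. By recurrence, $\psi^{-1}\xi$ has no component in any $V^u_\gamma$. So $\xi(x)\in\psi(x)V^0$ by (3).

Identify $V^0$ with $\mathbb R^c$ so that $\kappa$ acts orthogonally. An ergodic component $\hat X$ of the skew product $X\times_\kappa O(c)$ will be called the *frame extension*. On $\hat X$, the columns of $e(x,k)=\psi(x)k$ are fields forming a basis of $\psi(x)V^0$. By ergodicity, every field on every extension of $\hat X$ is a constant linear combination of them. In particular, fields always form a finite-dimensional space.

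We call a cocycle over $X$ *framed* if every field on every extension of $X$ is pulled back from $X$. This depends only on its cohomology class over $X$. Every cocycle as above becomes framed over $\hat X$.

## 2. Almost equivariant sections

*2.1 The defect.* Let $Z\subset\mathbb R^N$ be a closed smooth submanifold and $\mathcal K\subset \mathrm{Diff}^1(Z)$ a compact set. Let $L$ be a common bi-Lipschitz constant of the elements of $\mathcal K$ for the Euclidean distance. A *$\mathcal K$-cocycle* over a $\Gamma$-space $X$ is a measurable cocycle $\beta:\Gamma\times X\to \mathrm{Diff}^1(Z)$ with $\beta(s,x)\in\mathcal K$ for $s\in S$.

The group $\Gamma$ acts on the right on *sections*, that is, measurable maps $b:X\to Z$, by
$$b^\gamma(x)=\beta(\gamma,x)^{-1}b(\gamma x).$$
The fixed sections are called equivariant. Put
$$D_b(x)=\max_{s\in S}|b^s(x)-b(x)|,\qquad E(b)=\int D_b^{\,p}.$$

*2.2 Removing rare errors.*

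**Lemma (2.2).** *If $p$ is small enough in terms of $L$, there are $R,C,\eta>0$ with the following property. For every section $b$ of a $\mathcal K$-cocycle there is a section $b^*$ such that*
$$|b^*(x)-b(x)|\le C\max_{|\gamma|\le R}D_b(\gamma x), \tag{4}$$
*and such that $E(b^*)\le\frac12E(b)+4\tau^p$ for every $\tau>0$ with $\Pr(D_b>\tau)\le\eta$.*

*Proof.* We may assume $E=E(b)>0$. Let $\theta>0$ be a constant depending only on $(\Gamma,S)$, to be fixed at the end. Take $R,\epsilon,m$ from Lemma (1.2), and put $C=RL^R$. Telescoping along a word shows that (4) holds with $b^\gamma$ in place of $b^*$ whenever $|\gamma|\le R$. It also shows that
$$\|b^\gamma-b^{\gamma'}\|\le2CE\qquad(|\gamma|,|\gamma'|\le R). \tag{5}$$

Let $m_x$ be the image of $m$ under $\gamma\mapsto b^\gamma(x)$. Among the closed balls centered at atoms of $m_x$ and having $m_x$-mass $>\frac12$, take one of least radius, breaking ties by a fixed ordering of $\Gamma$. Let $b^*(x)$ be its center. Then (4) holds.

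Let $\phi_t(y)\in L^2(\mathbb R^N)$ be the unit vector proportional to $z\mapsto\exp(-2|z-y|^2/t^2)$. Then
$$\langle\phi_t(y),\phi_t(y')\rangle=\exp(-|y-y'|^2/t^2).$$
Put $d\sigma=pt^{p-1}dt$. Integration by parts gives $\int_0^\infty(1-e^{-r^2/t^2})\,d\sigma=c_pr^p$, where $c_p=\int_0^\infty u^{-p/2}e^{-u}du\le2$. The integrand is monotone in $r$, so
$$\int_0^\infty\big|e^{-r^2/t^2}-e^{-r'^2/t^2}\big|\,d\sigma\le2(L^p-1)r^p\qquad(r/L\le r'\le Lr). \tag{6}$$

Let $T=100C\tau$. Below, $\iint$ is taken over $X\times(T,\infty)$ with the measure $\Pr\otimes\sigma$. In the Hilbert space of square-integrable $L^2(\mathbb R^N)$-valued functions on this set, consider the points
$$v_\gamma(x,t)=\phi_t(b^\gamma(x))-\phi_t(b(x)).$$
The squared distance from $v_s$ to $v_1$ is at most $4E$. The numbers $|b^{\gamma s}(x)-b^{\gamma's}(x)|$ and $|b^\gamma(sx)-b^{\gamma'}(sx)|$ agree up to a factor $L$. By (5) and (6), Lemma (1.2) applies with $a=4E$ as soon as $2C(L^p-1)\le\epsilon$. Therefore
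$$\sum_s\iint|w-w_s|^2\le4\theta E, \tag{7}$$
where
$$w(x,t)=\sum_\gamma m(\gamma)\phi_t(b^\gamma(x)),\qquad w_s(x,t)=\sum_\gamma m(\gamma)\phi_t(b^{\gamma s}(x)).$$

Put $F=|w|^2\in[0,1]$. By (5) and (6) again, for small $p$ we have
$$\sum_s\iint\big|F(sx,t)-|w_s(x,t)|^2\big|\le\theta E .$$
Since $\big|F-|w_s|^2\big|\le2|w-w_s|$, it follows that
$$\sum_s\iint|F(sx,t)-F(x,t)|^2\le34\,\theta E. \tag{8}$$

Let $\eta^{-1}=200\,\#\{|\gamma|\le R\}$. With probability at least $0.995$, the support of $m_x$ has diameter at most $2C\tau$. Hence $\int F(x,t)\,dx\ge0.99$ for every $t>T$. By (1), (8) and Chebyshev's inequality,
$$\int_T^\infty\Pr\big(F(\cdot,t)<0.9\big)\,d\sigma\le C_1\theta E, \tag{9}$$
where $C_1$ depends only on $(\Gamma,S)$.

If $F(x,t)\ge0.9$, then some ball of radius $t$ about an atom of $m_x$ has mass $>\frac12$. By the choice of $b^*(x)$, so does the ball of radius $t$ about $b^*(x)$. Suppose in addition that $F(sx,t)\ge0.9$ and $|w-w_s|(x,t)\le0.1$. Then $\langle w,w_s\rangle\ge0.8$. Choose $\gamma,\gamma'$ independently with law $m$. The event
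$$|b^\gamma(x)-b^{\gamma's}(x)|>2t$$
has probability at most $0.2/(1-e^{-4})<\frac14$. The event
$$|b^\gamma(x)-b^*(x)|\le t\quad\text{and}\quad|b^{\gamma'}(sx)-b^*(sx)|\le t$$
has probability $>\frac14$. A pair lying in the second event and not in the first gives $|(b^*)^s(x)-b^*(x)|\le4Lt$.

Consequently
$$\Pr(D_{b^*}>4Lt)\le(1+|S|)\Pr\big(F(\cdot,t)<0.9\big)+100\sum_s\int|w-w_s|^2dx .$$
Integrating with (7) and (9), we get
$$E(b^*)=(4L)^p\int_0^\infty\Pr(D_{b^*}>4Lt)\,d\sigma\le(4L)^p\,(T^p+C_2\theta E),$$
where $C_2$ depends only on $(\Gamma,S)$. Take $\theta=1/(4C_2)$. Then take $p$ small enough for the conditions above and for $(4L)^p\le2$ and $(100C)^p\le2$. Q.E.D.

*2.3 Removing all errors.*

**Theorem (2.3).** *If $p$ is small enough in terms of $L$, there are $\delta,C>0$ with the following property. For every $\Gamma$-space, every $\mathcal K$-cocycle and every section $b$ with $E(b)<\delta$, there is an equivariant section $b'$ with $\|b'-b\|\le CE(b)$.*

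*Proof.* By iteration and completeness, it is enough to find a section $b'$ with $E(b')\le\frac12E(b)$ and $\|b'-b\|\le CE(b)$. Suppose this fails for $(X_k,\beta_k,b_k)$ with $\delta=1/k$ and $C=k$. Write $E(b_k)=r_k^p$, so that $0<r_k\to0$.

Let $A_k(\gamma,x)$ be the orthogonal projection of $\mathbb R^N$ to $T_{b_k(x)}Z$, followed by the derivative of $\beta_k(\gamma,x)$. Put
$$c_k(\gamma,x)=r_k^{-1}\big(b_k(\gamma x)-\beta_k(\gamma,x)b_k(x)\big).$$
For each $\gamma$, the matrices $A_k(\gamma,x)$ and the numbers $\|c_k(\gamma,\cdot)\|$ are bounded. Since $\mathcal K$ is compact, the pairs $(A_k,c_k)$ satisfy the identities
$$A(\gamma\gamma',x)=A(\gamma,\gamma'x)A(\gamma',x),\qquad c(\gamma\gamma',x)=c(\gamma,\gamma'x)+A(\gamma,\gamma'x)c(\gamma',x) \tag{10}$$
up to errors tending to zero in measure.

Map $X_k$ equivariantly to the shift space $\Omega=(\mathrm{Mat}_N(\mathbb R)\times\mathbb R^N)^{\Gamma\times\Gamma}$ by
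$$\iota_k(x)=\big(A_k(\gamma,\gamma'x),\,c_k(\gamma,\gamma'x)\big)_{\gamma,\gamma'}.$$
The laws are tight, so we may assume they converge. Inequality (1) passes to the limit for bounded continuous functions. Hence the limit measure is ergodic, as in [GW].

On $\Omega$ the coordinate functions $A,c$ satisfy (10) exactly. So $v\mapsto A(\gamma,\omega)v-c(\gamma,\omega)$ is a cocycle of invertible affine maps on the bundle $\operatorname{Im}A(1,\omega)$. Its linear part is bounded, and $c(\gamma,\cdot)\in L^p$ by Fatou's lemma. By 1.3(a) there is a section $\xi$ of this bundle with
$$\xi(s\omega)=A(s,\omega)\xi(\omega)-c(s,\omega).$$
By Lemma (1.1), $\xi\in L^p$.

Approximate $\xi$ in $L^p$ by bounded continuous functions, compose them with $\iota_k$, and diagonalize. We get maps $\xi_k:X_k\to\mathbb R^N$ with $\|\xi_k\|$ bounded such that, in measure,
$$\xi_k-A_k(1,\cdot)\xi_k\to0,\qquad c_k(s,x)+\xi_k(sx)-A_k(s,x)\xi_k(x)\to0 .$$
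Let $\tilde b_k(x)$ be a measurably chosen point of $Z$ nearest to $b_k(x)+r_k\xi_k(x)$. Then $|\tilde b_k-b_k|\le2r_k|\xi_k|$. So $\|\tilde b_k-b_k\|$ and $E(\tilde b_k)$ are at most $C'r_k^p$, with $C'$ independent of $k$. Moreover, the last display shows that $D_{\tilde b_k}/r_k\to0$ in measure.

By (4), this last property is preserved by the operation $b\mapsto b^*$. So we may apply Lemma (2.2) any fixed number $n$ of times, each time with $\tau=o(r_k)$. The resulting section $b_k'$ satisfies
$$E(b_k')\le2^{-n}C'r_k^p+o(r_k^p),\qquad\|b_k'-b_k\|=O(r_k^p).$$
For $2^{-n}C'\le\frac14$ and large $k$, this is a contradiction. Q.E.D.

## 3. Nearby equivariant maps

The $C^1$ topology is metrizable, so it suffices to prove our theorems along sequences. From now on fix actions $\alpha_k\to\alpha_0$ in $C^1$, and let $\mathcal A=\{\alpha_0,\alpha_1,\dots\}$. This is a compact set. Embed $M$ in $\mathbb R^N$. Fix $p$ so small that Theorem (2.3) applies to the actions in $\mathcal A$, regarded as constant cocycles, and that Lemma (1.1) applies with $q\le2p$.

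For $\alpha\in\mathcal A$, let $\mathcal B_\alpha(X)$ be the complete metric space of $\alpha$-equivariant maps $X\to M$. By Theorem (2.3),
$$\sup_X\ \sup_{b\in\mathcal B_\alpha(X)}\operatorname{dist}\big(b,\mathcal B_{\alpha'}(X)\big)\to0\quad\text{as }d_{C^1}(\alpha,\alpha')\to0 . \tag{11}$$
Each $b\in\mathcal B_\alpha(X)$ has a derivative cocycle on $b^*TM$. We speak of *fields along $b$*, and we call $b$ *framed* if this cocycle is framed.

*3.1 Almost equivariant vectors.*

**Lemma (3.1).** *Let $A_k$ be linear cocycles on Euclidean vector bundles of fixed rank over $\Gamma$-spaces $X_k$, uniformly bounded on $S$. Let $w_k$ be a tight sequence of sections with $w_k(sx)-A_k(s,x)w_k(x)\to0$ in measure for $s\in S$. Then there are fields $\xi_k$ with $\xi_k-w_k\to0$ in measure.*

*Proof.* Trivialize the bundles isometrically, with fiber $V$. Apply Theorem (2.3), with its own exponent, to $Z=\mathbb P(V\oplus\mathbb R)$ and the sections $[w_k:1]$. By tightness, for large $k$ the resulting equivariant section lies in the affine chart $V$ with positive probability. By ergodicity it does so almost everywhere. Tightness also turns closeness in measure in $Z$ into closeness in measure in $V$. Q.E.D.

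*3.2 Linearization.* In the next lemma the space, the actions, the maps and the fields all vary along a sequence, whose index is suppressed.

**Lemma (3.2).**

(a) *Let $b\in\mathcal B_\alpha(X)$ and $b'\in\mathcal B_{\alpha'}(X)$, with $\|b-b'\|\to0$ and $d_{C^1}(\alpha,\alpha')\to0$. Eventually there is a measurable isomorphism $B:b^*TM\to b'^*TM$ intertwining the derivative cocycles. Its difference from the inclusion of $b^*TM$ in $\mathbb R^N$ tends to zero in measure.*

(b) *Let $b\ne b'\in\mathcal B_\alpha(X)$, with $\|b'-b\|\to0$. There are fields $\xi$ along $b$ with $\|b'-b-\xi\|=o(\|b'-b\|)$.*

(c) *Let $\xi$ be fields along $b\in\mathcal B_\alpha(X)$, with $\|\xi\|\to0$. There are $b'\in\mathcal B_\alpha(X)$ with $\|b'-b-\xi\|=o(\|\xi\|)$.*

*Proof.* (a) Apply Lemma (3.1) to the bundle $\mathrm{Hom}(b^*TM,b'^*TM)$ and the orthogonal projections $T_{b(x)}M\to T_{b'(x)}M$. The resulting intertwiner is invertible with positive probability, hence almost everywhere.

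(b) Put $r^p=\|b'-b\|$ and $w=(b'-b)/r$. The sequence $w$ is tight, its normal component tends to zero in measure, and its tangential component satisfies the hypothesis of Lemma (3.1). So $w-\xi/r\to0$ in measure for some fields $\xi$. Both $|w|$ and $|\xi/r|$ have bounded medians and satisfy Lemma (1.1) with $u=0$. They are therefore bounded in $L^{2p}$, and $\|w-\xi/r\|\to0$.

(c) Let $\tilde b$ be a point of $M$ nearest to $b+\xi$. By compactness of $\mathcal A$, there is a bounded function $\omega$, with $\omega(t)\to0$ as $t\to0$, such that $|\tilde b-b-\xi|$ and $D_{\tilde b}$ are pointwise at most $\omega(|\xi|)|\xi|$. By Cauchy–Schwarz and Lemma (1.1),
$$\big\|\omega(|\xi|)\,\xi\big\|\le\Big(\int\omega(|\xi|)^{2p}\Big)^{1/2}\sqrt8\,\|\xi\|=o(\|\xi\|).$$
Now apply Theorem (2.3) to $\tilde b$. Q.E.D.

*3.3 A framed map determines its neighbors.*

**Proposition (3.3).** *There is $\delta>0$ with the following property. Let $\alpha\in\mathcal A$, let $b\in\mathcal B_\alpha(X)$ be framed, and let $\phi:Y\to X$ be an extension. Then every $b'\in\mathcal B_\alpha(Y)$ with $\|b'-b\circ\phi\|<\delta$ is pulled back from $X$.*

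*Proof.* Otherwise there is a sequence of counterexamples with $\delta\to0$. Regard $\mathcal B_\alpha(X)$ as a closed subset of $\mathcal B_\alpha(Y)$, and let $\ell>0$ be its distance from $b'$. Choose $b''\in\mathcal B_\alpha(X)$ with $\|b'-b''\|\le2\ell$.

Since $\|b''-b\|\to0$, the map $b''$ is eventually framed, by Lemma (3.2a). By (3.2b) there is a field $\xi$ on $Y$ along $b''$ with $\|b'-b''-\xi\|=o(\ell)$. This field is defined on $X$. Applying (3.2c) on $X$, we get an element of $\mathcal B_\alpha(X)$ at distance $o(\ell)$ from $b'$. This is a contradiction. Q.E.D.

*3.4 Entropy and exponents.*

**Corollary (3.4).** *There is $\delta>0$ with the following property. If $b\in\mathcal B_\alpha(X)$ and $b'\in\mathcal B_{\alpha'}(X)$ satisfy $\|b-b'\|<\delta$ and $d_{C^1}(\alpha,\alpha')<\delta$, then their laws $\nu,\nu'$ have the same Lyapunov exponents and the same entropy for every $\gamma\in\Gamma$.*

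*Proof.* The exponents agree by Lemma (3.2a).

By (11) there is $b''\in\mathcal B_{\alpha'}(M,\nu)$ close to the identity map. Let $\hat X$ be the frame extension of $(M,\nu)$ for the derivative cocycle of $b''$. Join $X$ and $\hat X$ over $(M,\nu)$. On the joining, $b'$ is a function on $\hat X$, by Proposition (3.3). Thus $(M,\nu')$ is a factor of an isometric extension of $(M,\nu)$. Isometric extensions add no entropy, so $h_{\nu'}(\alpha'(\gamma))\le h_\nu(\alpha(\gamma))$. The situation is symmetric. Q.E.D.

## 4. The centralizer and persistence of invariant measures

*4.1 The group of symmetries.* Let $\mu$ be an ergodic $\alpha_0$-invariant probability measure, and let $\hat X$ be its frame extension. Using the frame $e$ of 1.3(c), we identify $\hat X$ with the bundle $\mathrm{Hom}(\mathbb R^c,TM)$, carrying an ergodic measure $\hat\mu$. The projection $f_0:\hat X\to M$ is framed, and the fields along it are the maps $et$ with $t\in\mathbb R^c$.

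Let $\mathcal C$ be the group of automorphisms of $(\hat X,\hat\mu)$ commuting with $\Gamma$. It is a Polish group under convergence in measure. It acts isometrically on each $\mathcal B_\alpha(\hat X)$ by precomposition, and we write $bg$ for $b\circ g$.

*4.2 Nearby copies of $\mu$.*

**Lemma (4.2).** *Let $\phi_k:Y_k\to\hat X$ be extensions. Let $b_k\in\mathcal B_{\alpha_0}(Y_k)$ have law $\mu$, and suppose $\|b_k-f_0\phi_k\|\to0$. Then for large $k$ we have $b_k=f_0g_k\phi_k$, where $g_k\in\mathcal C$ and $g_k\to1$.*

*Proof.* By Proposition (3.3) we may take $Y_k=\hat X$ and $\phi_k=\mathrm{id}$. Let $B_k$ be given by Lemma (3.2a). The equivariant maps
$$u_k=(b_k,B_ke):\hat X\to\mathrm{Hom}(\mathbb R^c,TM)$$
tend to the identity in measure.

Join the law of $u_k$ with $\hat\mu$ over $\mu$. On the joining the two frames differ by a constant matrix, by 1.3(c). So the law of $u_k$ is the right translate $\hat\mu R_k$ for some $R_k\in GL_c(\mathbb R)$. Since $\hat\mu R_k\to\hat\mu$, the matrices $R_k$ are bounded, and each of their limit points is invertible and stabilizes $\hat\mu$. Changing $R_k$ by elements of the stabilizer, we may assume $R_k\to1$. Then $g_k=u_kR_k^{-1}$ is equivariant, preserves $\hat\mu$, tends to the identity, and satisfies $f_0g_k=b_k$.

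It remains to see that $g_k$ is invertible. Regard $g_k:\hat X\to\hat X$ as an extension. By Proposition (3.3), $f_0=b_k'g_k$ for some $b_k'\in\mathcal B_{\alpha_0}(\hat X)$. We have $b_k'\to f_0$, so $b_k'$ is eventually framed. The columns of $e$ are fields along $b_k'g_k$, so they too are functions of $g_k$. Thus the identity map $(f_0,e)$ is a function of $g_k$. Q.E.D.

*4.3 Powers.*

**Lemma (4.3).** *Let $g_k\to1$ in $\mathcal C$. Let $f_k'=f_0$ for all $k$, or else let $f_k'\in\mathcal B_{\alpha_k}(\hat X)$ tend to $f_0$. Put $w_k=f_k'g_k-f_k'$. Then for each fixed $n\ge1$,*
$$\|f_k'g_k^n-f_k'-nw_k\|=o(\|w_k\|).$$

*Proof.* We may assume $r_k^p=\|w_k\|>0$. Note that $r_k\to0$. By Lemma (3.2a,b), there are $t_k\in\mathbb R^c$ with $w_k/r_k-B_ket_k\to0$ in measure. By tightness the $t_k$ are bounded. So every subsequence has a further subsequence along which $w_k/r_k\to et$ in measure, for some $t$. By Lemma (1.1) the convergence holds in $L^p$.

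Since $\|(et)\circ g_k^j-et\|\to0$, we get $\|w_k\circ g_k^j-w_k\|=o(r_k^p)$ for each $j$. Finally,
$$f_k'g_k^n-f_k'=\sum_{j=0}^{n-1}w_k\circ g_k^j .$$
Q.E.D.

*4.4 Roots.*

**Proposition (4.4).** *$\mathcal C$ is a Lie group. In particular, if $g_k\to1$ and $n\ge1$, then for large $k$ we have $g_k=u_k^n$ with $u_k\to1$.*

*Proof.* By the Gleason–Yamabe theorem [MZ], it is enough to show that $\mathcal C$ is locally compact and has no small subgroups.

By Lemma (3.2b) there is $r_0>0$ such that, for $r\le r_0$, every closed $r$-ball about a point $b\in\mathcal B_{\alpha_0}(\hat X)$ lies within $r/10$ of the set
$$\{b+\xi:\ \xi\text{ a field along }b,\ \|\xi\|\le2r\}.$$
This set is compact, because fields form a finite-dimensional space. So the ball is covered by finitely many balls of radius $r/2$. Iterating, we see that the closed $r_0$-ball about $f_0$ is compact.

Let $g_k$ lie in the closed symmetric neighborhood $U=\{g:\|f_0g-f_0\|\le r_0\}$ of $1$. Along a subsequence, $f_0g_k\to b$. The frames $e\circ g_k$ have a fixed law and consist of fields along $f_0g_k$. Lemma (3.2a) identifies these with a bounded sequence of fields along $b$. So a further subsequence of the maps $g_k$ converges in measure. The same holds for $g_k^{-1}$, and the two limits are mutually inverse elements of $\mathcal C$. Hence $U$ is compact.

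Now let $H_k$ be subgroups shrinking to $1$, and put $\ell_k=\sup_{g\in H_k}\|f_0g-f_0\|$. If $\ell_k>0$ infinitely often, choose $g_k\in H_k$ with $\|f_0g_k-f_0\|\ge(1-1/k)\ell_k$. By Lemma (4.3), for large $k$,
$$\|f_0g_k^2-f_0\|=(2^p+o(1))\,\ell_k>\ell_k, \tag{12}$$
which is impossible. So eventually $f_0g=f_0$ for all $g\in H_k$. Such a $g$ is determined by the constant matrix $R(g)$ with $e\circ g=eR(g)$. The groups $R(H_k)$ shrink to $1$ in $GL_c(\mathbb R)$, so they are eventually trivial. Q.E.D.

*4.5 Persistence.* By (11), for large $k$ there are maps $h_k\in\mathcal B_{\alpha_k}(M,\mu)$ tending to the identity. We fix such a sequence. The following is the sequential form of Theorem (4.5) of the introduction.

**Theorem (4.5).** *For large $k$, the map $h_k$ is an isomorphism from $(\alpha_0,\mu)$ to $(\alpha_k,h_{k*}\mu)$.*

*Proof.* Suppose that $h_k$ fails to be essentially injective for infinitely many $k$. Then the relative square of $\mu$ over $h_k$ has an ergodic component which is not carried by the diagonal and has both marginals equal to $\mu$. Its two coordinates satisfy
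$$x_1\ne x_2,\qquad h_kx_1=h_kx_2,\qquad\|x_1-x_2\|\le2\|h_k-\mathrm{id}\|\to0 .$$
Pass to an extension on which $x_1=f_0\phi$, where $\phi$ is a factor map to $\hat X$. By Lemma (4.2), $x_2=f_0g\phi$ for some $g\in\mathcal C$. Hence the group
$$H_k=\{g\in\mathcal C:\ h_kf_0g=h_kf_0\}$$
satisfies
$$0<\ell_k:=\sup_{g\in H_k}\|f_0g-f_0\|\le2\|h_k-\mathrm{id}\|\to0 .$$

Choose $g_k\in H_k$ with $\|f_0g_k-f_0\|\ge(1-1/k)\ell_k$. By Lemma (4.2) we can arrange $g_k\to1$ without changing $f_0g_k$, and so without leaving $H_k$. Now (12) gives a contradiction. Q.E.D.

## 5. Measures satisfying the entropy formula

*5.1 Pesin measures.* For an invariant probability measure of a $C^2$ diffeomorphism, the entropy is at most the integral of the sum of the positive Lyapunov exponents [Ru]. Equality holds if the measure is absolutely continuous [Pe]. Equality implies that the conditional measures on unstable manifolds are absolutely continuous [LY, Theorem A]. None of these statements requires ergodicity.

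Call an ergodic invariant measure of a $C^2$ action $\alpha$ a *Pesin measure* if equality holds for every $\alpha(\gamma)$. Both sides of the inequality are integrals over the $\Gamma$-ergodic components, and $\Gamma$ is countable. Hence almost every ergodic component of an absolutely continuous invariant probability measure is a Pesin measure.

*5.2 Uniqueness.*

**Proposition (5.2).** *Let $\alpha_0$ be a $C^2$ action preserving an ergodic smooth probability volume $\mu$. Then $\mu$ is its only Pesin measure.*

*Proof.* Let $\nu$ be a Pesin measure. Apply (2) to the derivative cocycle over $\nu$, obtaining frames $\psi_x:V\to T_xM$. Fix a Riemannian metric. For $\chi\in L^1(V)$, let $T_\epsilon\chi$ be the image of $\nu\otimes\chi\,dv$ under
$$(x,v)\mapsto\exp_x(\epsilon\psi_xv).$$
This is an absolutely continuous signed measure, of total variation at most $\int|\chi|$.

We use two elementary remarks.

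(i) For fixed $x$, replace $\exp_x$ by another $C^1$ map with the same value and derivative at $0$. This changes the image of $\chi\,dv$ by $o(1)$ in total variation as $\epsilon\to0$, because the rescaled transition maps tend to the identity in $C^1$ on compact sets.

(ii) An $L^1$ function with zero integral on almost every coset of a subspace $W$ lies in the closed span of the differences $\chi-\chi(\cdot-u)$, $u\in W$. This follows from the Hahn–Banach theorem.

We claim that
$$T_\epsilon\big(\chi-\chi(\cdot-u)\big)\to0\quad\text{in total variation, for }u\in V^+ . \tag{13}$$
By (3) and telescoping, we may assume $u\in V^u_\gamma$. By [LY], $\nu$ is an integral of absolutely continuous measures on local unstable manifolds of $\alpha_0(\gamma)$. These manifolds are tangent to $\psi_xV^u_\gamma$. By dominated convergence it suffices to treat one such measure, in a $C^1$ chart where the manifold is $\mathbb R^a\subset\mathbb R^d$.

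By (i), we may replace $\exp_x(\epsilon\psi_xv)$ by $x+\epsilon\psi_xv$. The measure to be estimated is then the image, under $(x,v)\mapsto x+\epsilon v$, of a function $K\in L^1(\mathbb R^a\times\mathbb R^d)$ independent of $\epsilon$. Since $\psi_xu\in\mathbb R^a$, the function $K(x,\cdot)$ has zero integral on the cosets of $\mathbb R^a$. By (ii), $K$ lies in the closed span of the functions
$$\varphi(x)\big(\zeta(v)-\zeta(v-t)\big),\qquad \varphi\in L^1(\mathbb R^a),\ \zeta\in L^1(\mathbb R^d),\ t\in\mathbb R^a .$$
The image of such a function has total variation at most
$$\int|\varphi-\varphi(\cdot-\epsilon t)|\cdot\int|\zeta|,$$
which tends to zero. This proves (13).

Now let $\chi$ be a Gaussian probability density invariant under the compact group in (2), and put $\nu_\epsilon=T_\epsilon\chi$. By (2), (i) and the invariance of $\nu$,
$$\alpha_0(s)_*\nu_\epsilon-T_\epsilon(\pi(s)_*\chi)\to0$$
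in total variation. The map $\pi(s)$ acts trivially on $V/V^+$, so $\pi(s)_*\chi-\chi$ has zero integral on the cosets of $V^+$. By (ii) and (13), $\alpha_0(s)_*\nu_\epsilon-\nu_\epsilon\to0$ in total variation.

The square roots of the densities $d\nu_\epsilon/d\mu$ are therefore almost invariant unit vectors in $L^2(\mu)$. By (1) they tend to $1$, so $\nu_\epsilon\to\mu$. But $\nu_\epsilon\to\nu$ weakly. Q.E.D.

## 6. Local rigidity

In this section all the actions $\alpha_k$ are $C^2$, and $\mu$ is an ergodic smooth probability volume preserved by $\alpha_0$. We keep the notation of Section 4, and put
$$f_k=h_kf_0\in\mathcal B_{\alpha_k}(\hat X),\qquad\mu_k=h_{k*}\mu .$$

*6.1 The measure $\mu_k$ cannot be deformed.*

**Proposition (6.1).** *There is $\delta>0$ such that, for large $k$, every $b\in\mathcal B_{\alpha_k}(\hat X)$ with $\|b-f_k\|<\delta$ has law $\mu_k$.*

*Proof.* By Corollary (3.4), an element of $\mathcal B_{\alpha_0}(\hat X)$ close to $f_0$ has a Pesin measure as its law. By Proposition (5.2), this law is $\mu$. So by Lemma (4.2) there is $\delta>0$ such that the $2\delta$-ball about $f_0$ in $\mathcal B_{\alpha_0}(\hat X)$ lies in the orbit $f_0\mathcal C$.

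Put
$$\ell_k=\sup\{\operatorname{dist}(b,f_k\mathcal C):\ b\in\mathcal B_{\alpha_k}(\hat X),\ \operatorname{dist}(b,f_k\mathcal C)<\delta\}.$$
Every element of the closure of $f_k\mathcal C$ has law $\mu_k$. It is therefore enough to show that $\ell_k=0$ for large $k$.

First, $\ell_k\to0$. Indeed, after moving $b$ by $\mathcal C$ we may assume $\|b-f_k\|<\delta$. By (11), $b$ is within $o(1)$ of an element of $\mathcal B_{\alpha_0}(\hat X)$, uniformly in $b$. That element has the form $f_0g$, and $\|f_0g-f_kg\|=\|f_0-f_k\|\to0$.

Suppose that $\ell_k>0$ infinitely often, and work along this subsequence. Choose $b_k\in\mathcal B_{\alpha_k}(\hat X)$ with
$$\operatorname{dist}(b_k,f_k\mathcal C)>\ell_k/2,\qquad\|b_k-f_k\|<2\ell_k .$$
By Lemma (3.2b) there are fields $\xi_k$ along $f_k$ with
$$\|b_k-f_k-\xi_k\|=o(\ell_k). \tag{14}$$

We will go $n$ times as far in the direction $\xi_k$, return to the orbit, and take an $n$-th root. Fix $n$ with $n^p\ge8$. By Lemma (3.2c) there are $b_k'\in\mathcal B_{\alpha_k}(\hat X)$ with $\|b_k'-f_k-n\xi_k\|=o(\ell_k)$. Since $\|b_k'-f_k\|\to0$, the definition of $\ell_k$ gives $g_k\in\mathcal C$ with $\|b_k'-f_kg_k\|\le2\ell_k$. Hence
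$$\|f_kg_k-f_k-n\xi_k\|\le2\ell_k+o(\ell_k). \tag{15}$$

It follows that $f_0g_k\to f_0$. By Lemma (4.2) we can arrange $g_k\to1$ without changing $f_0g_k$, and so without changing $f_kg_k=h_kf_0g_k$. By Proposition (4.4), $g_k=u_k^n$ with $u_k\to1$. Put $w_k=f_ku_k-f_k$. Lemma (4.3) and (15) give first $\|w_k\|=O(\ell_k)$, and then
$$n^p\|w_k-\xi_k\|\le2\ell_k+o(\ell_k).$$
Together with (14), this yields $\|b_k-f_ku_k\|\le\ell_k/4+o(\ell_k)$. This contradicts the choice of $b_k$. Q.E.D.

*6.2 Conclusion.* The following is the sequential form of Theorem (6.2) of the introduction.

**Theorem (6.2).** *For large $k$, the measure $\mu_k$ is absolutely continuous, it is the only absolutely continuous invariant probability measure of $\alpha_k$, and $h_k:(\alpha_0,\mu)\to(\alpha_k,\mu_k)$ is an isomorphism.*

*Proof.* The last assertion is Theorem (4.5).

We show that for large $k$ every Pesin measure of $\alpha_k$ equals $\mu_k$. Let $\nu_k$ be Pesin measures of $\alpha_k$, given along any subsequence. Let $b_k$ be the identity map of the $\Gamma$-space $(M,\nu_k)$. By (11) there are $x_k\in\mathcal B_{\alpha_0}(M,\nu_k)$ with $\|x_k-b_k\|\to0$. For large $k$, the law of $x_k$ is a Pesin measure by Corollary (3.4), and so it is $\mu$ by Proposition (5.2).

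Pass to an extension on which $x_k=f_0\phi_k$, where $\phi_k$ is a factor map to $\hat X$. Then $\|b_k-f_k\phi_k\|\to0$. The maps $f_k$ are eventually framed, by Lemma (3.2a). By Proposition (3.3), $b_k$ is pulled back from an element of $\mathcal B_{\alpha_k}(\hat X)$ at distance $o(1)$ from $f_k$. By Proposition (6.1), $\nu_k=\mu_k$ for large $k$.

By 5.1, every absolutely continuous invariant probability measure of $\alpha_k$ therefore equals $\mu_k$.

Such a measure exists, by the argument of [Se], [KLZ]. The Jacobians of $\alpha_k(s)$ tend uniformly to $1$. So the constant function is almost invariant in the unitary representation of $\Gamma$ on $L^2(M,\mu)$ defined by $\alpha_k$. By property (T), for large $k$ there is an invariant unit vector $v$, and $|v|^2\mu$ is an invariant probability measure. Q.E.D.
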